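# Topological Mirror Symmetry from the Defining Equations.

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

Strominger, Yau and Zaslow [14] predicted that mirror Calabi–Yau threefolds fibre over a common base in dual three-tori. Gross [4] made the topological part of this prediction precise. He singled out the well-behaved fibrations with semistable fibres, and gave a recipe for dualizing them: dualize the smooth fibres, then glue in standard models along the discriminant. We give a short proof of his main theorem [4, Theorem 0.2].

**Theorem 0.1.** *A non-singular quintic threefold has a well-behaved $T^3$-fibration over $S^3$ with semistable fibres. The total space of the dual fibration is diffeomorphic to the minimal model $W$ of the mirror quintic obtained by cutting each two-face of the quintic's Newton simplex into 25 triangles by lines parallel to its sides.*

In [4] both manifolds are assembled abstractly and then recognized by Wall's classification. This requires their integral cohomology, their Pontrjagin classes, and the cubic form on a lattice of rank 101. We start instead from the hypersurfaces, and compute no invariants. One construction, applied twice, gives a more general statement about Batyrev's mirror pairs [2].

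**Theorem 0.2.** *Let $\Delta,\nabla$ be dual four-dimensional reflexive polytopes, with coherent unimodular triangulations of their boundaries. Let $Z,\check Z$ be non-singular anticanonical hypersurfaces in the two resulting toric fourfolds. Then $Z$ has a well-behaved $T^3$-fibration over $S^3$ with semistable fibres, and the total space of its dual is homeomorphic to $\check Z$.*

In §1 we recall the definition of the dual and write its local models as equations. In §2 we cut off the small monomials in the equation of $Z$, one at a time in a fixed order. This presents $Z$ as a quotient of a set $\{h\ge0\}\subseteq S^3\times T^4$. In §3 we project to $S^3$. Because of the ordering, a shear in one coordinate shrinks the discriminant to a graph and turns $h$ into exactly the equations of §1. The duality is then read off from the lattices. The quintic is treated in §4.

Much of the framework is borrowed. Cutting off monomials is the localization of Mikhalkin [8] and Abouzaid [1], which descends from Viro's patchworking. Fibring over the boundary of the moment polytope is due to Zharkov [16]. Ruan [10,11] used gradient flows, and a deformation of amoebas onto graphs, to construct fibrations with dual monodromy on mirror hypersurfaces. The open sets and lattices of §3 are those of Haase and Zharkov [6], who credit an idea of Morrison and compare the fibrations away from the discriminant. The local equations are standard variants of an example of Harvey and Lawson [7]. Comparisons more general than Theorem 0.2 were announced by Gross [5] and by Ruddat and Zharkov [13], and our shear takes the place of the isotopy of [12]. What seems to be new is the ordered cut-off, and the elementary treatment of the singular fibres which it allows.

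We take only definitions from [4]. As there, the fibrations are merely continuous. Wall's theorem appears once, at the very end, to say that the choice of smooth structure on the dual is immaterial.

## §1. Standard Compactifications.

**Definition 1.1** ([4, Definitions 1.1, 1.2, 1.8]). Let $f:X\to B$ be a proper map with connected fibres from a topological $2n$-manifold to an $n$-manifold, whose fibres over a dense open set $B_0=B-\Gamma$ are $n$-tori. It is *admissible* if there is an open set $X^\#\subseteq X$, whose complement has image $\Gamma$, such that:

1. each $X_b-X_b^\#$ is a finite union of locally closed submanifolds of dimension at most $n-2$;
2. locally over $B$, $X^\#$ is the quotient of a rank $n$ vector bundle by the sheaf of lattices $H_c^{n-1}(X_b^\#,\mathbf Z)$, and the quotient map is a local homeomorphism;
3. $R^nf_*\mathbf Z\cong\mathbf Z$.

It is *well-behaved* if moreover $n=2$ and $\Gamma$ is discrete, or $n=3$, $\Gamma$ is a graph, and:

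4. near a point of an edge, $f$ is the product of $(0,1)\times S^1\to(0,1)$ with a well-behaved $T^2$-fibration over a disk having one singular fibre;
5. over a punctured neighbourhood $S^2\times(0,1)$ of each vertex, $f$ is the product of the identity of $(0,1)$ with a map from a five-manifold to $S^2$.

A fibre is *semistable* if its local monodromy group is unipotent.

Fix a smooth function $\chi:\mathbf R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$, $\chi'>0$ on $(-1,1)$, and $\chi(v)+\chi(-v)=1$. Given a smooth complex-valued function $g$, a new real variable $v$ and a new angle $\omega$, form
$$(1-\chi(v))\,g+\chi(v)e^{i\omega}.\tag{1.1}$$
*If $0$ is a regular value of $g$, it is a regular value of* (1.1). Indeed, at a zero with $\chi(v)=0$ the differential is $dg$. At any other zero, $0<\chi(v)<1$ and $g$ is a negative multiple of $e^{i\omega}$. The derivatives in $v$ and $\omega$ are then positive multiples of $e^{i\omega}$ and $ie^{i\omega}$.

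Starting from $g=1$ and applying (1.1) twice gives
$$p=1-\chi(u_1)+\chi(u_1)e^{i\omega_1},\qquad q(u_1,v,\omega)=(1-\chi(v))\,p+\chi(v)e^{i\omega_2}.$$
The function $p$ vanishes only at $(u_1,\omega_1)=(0,\pi)$. Define $\eta(u_1,\omega_1)\in[-1,0]$ by $\chi(\eta)=|p|/(1+|p|)$. It is continuous, and is zero for $|u_1|\ge1$.

*Example 1.2. The three models.* For $k=1$ or $2$ and a function $w(u,\omega)$ on $\mathbf R^{3-k}\times T^{3-k}$, put
$$X_w=\{(x,u,\omega)\in\mathbf C^{k+1}\times\mathbf R^{3-k}\times T^{3-k}\mid x_0\cdots x_k=w(u,\omega)\}.$$
Map $X_w$ to $\mathbf R^3$ by $(r,u)$, where $r_j=|x_j|-|x_0|$ for $1\le j\le k$. The models are:

- the *edge* model: $k=1$, $w=p$;
- the *positive* model: $k=2$, $w=p$;
- the *negative* model: $k=1$, $w=q(u_1,u_2+\eta,\omega)$.

Each $X_w$ is a manifold, by the remark after (1.1), using $v=u_2+\eta$ as a coordinate in the last case.

The torus $K\cong T^k$ of rotations of the $x_j$ preserving their product acts on $X_w$, with quotient $Y=\mathbf R^3\times T^{3-k}$. Let $X_w^\#$ be the set where at most one $x_j$ vanishes. It is a principal $K$-bundle over $Y-S$, for a closed set $S$ whose image in $\mathbf R^3$ is $\Gamma$. In the edge and positive models, $\Gamma$ is respectively a line and a union of three rays, and $S=\Gamma\times\{\omega_1=\pi\}$. In the negative model, the choice of $\eta$ gives
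$$S=\{r=u_2=0,\ p\ne0,\ \omega_2=\pi+\arg p\}\ \cup\ \{r=u_1=0,\ u_2\le0,\ \omega_1=\pi\}.\tag{1.2}$$
Thus $\Gamma$ is a letter T, with *bar* $r=u_2=0$ and *stem* $r=u_1=0$, $u_2\le0$. The surface $S$ is a locally flat pair of pants, with circles over the three legs and a theta graph over the vertex.

In each case the $K$-bundle is trivial on $\{b\}\times T^{3-k}$ for $b\notin\Gamma$. On a small sphere linking $S$, it is induced from the Hopf bundle by the inclusion of the stabilizing circle. These are the properties by which the models of types $(2,2)$, $(1,2)$ and $(2,1)$ are defined in [4, Examples 2.6(3), 2.10 and 2.6(4)].

**Definition 1.3.** Let $\Gamma\subseteq B\cong S^3$ be a trivalent graph, $\Lambda$ a local system of rank three lattices on $B_0$, and $T(\Lambda)=\Lambda\otimes S^1$ its torus bundle. A *standard compactification* of $T(\Lambda)$ is a fibration $f:X\to B$ extending it, with the following properties.

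- The zero section extends over $B$.
- $\Gamma$ is covered by balls, one for each vertex and each edge, overlapping only at the ends of the edges. Over each ball, $f$ is identified with a restriction of one of the models.
- Under these identifications, $K$ acts on the fibres of $T(\Lambda)$ by translations, and $\omega$ is a homomorphism on each fibre.

The *dual* of $f$ is formed by compactifying $T(\Lambda^\vee)$ in the same way.

This is the construction of [4, Theorem 2.1 and Corollary 2.2], with gluing maps that respect the torus actions, as they do in the proof of [4, Theorem 4.4]. The pair of pants is left there as a free choice, a theta graph over the vertex being preferred. We fix the choice (1.2). Moving $S$ by a compactly supported isotopy of $Y$ would not change the total space, since the isotopy lifts to the circle bundle.

The next two propositions justify the definition. Their proofs are independent of §§2 and 3.

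**Proposition 1.4.** *A standard compactification is well-behaved, with semistable fibres.*

Proof. Condition (1) is clear. The local monodromy is trivial on $H_1(K)$ and on the quotient $H_1(T^{3-k})$, so it is unipotent. We have $H^3(X_b)=H^3_c(X_b^\#)=\mathbf Z$, generated by the class of a point. A product neighbourhood of a local section shows that $R^3f_*\mathbf Z$ is locally constant. As $B=S^3$, (3) follows.

For (4), take a small ball $U$ about a point of an edge in any model. Dividing by the stabilizing circle gives $U\times T^2$, with fixed locus $S=\Gamma\times\{\pi\}\times S^1$ in suitable angles. On the bar use $(\omega_2-\arg p,\omega_1)$, and in the positive model use $(\omega_1,\arg x_j)$ with $x_j\neq0$. The fibration is recovered from the circle bundle over $U\times T^2-S$ by adding a copy of $S$. By the Thom isomorphism, that bundle is determined by its degrees on $T^2$ and on a linking sphere, which are $0$ and $\pm1$. So we have the edge model, in *any* coordinates on $U$ in which $\Gamma$ is an axis. That model is the product of $\mathbf R\times S^1\to\mathbf R$ with $\{x_0x_1=p\}\to\mathbf R^2$, whose admissibility is checked just as for the positive model.

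In particular, near each point of a punctured ball about a vertex, $f$ is a product in the radial direction. The usual partition of unity proof that a bundle over $S^2\times(0,1)$ is pulled back from $S^2$ uses only this property. It gives (5).

For (2), let $\tilde X$ be the space of homotopy classes of paths in the fibres of $X_w^\#$, starting on the section $\omega=0$, $x_j>0$. It maps to $X_w^\#$ by a local homeomorphism. We shall give three multivalued continuous functions $F_i$ on $X_w^\#$, with branches differing by functions of $b$, whose increments along paths map each $\tilde X_b$ bijectively onto $\mathbf R^3$. By invariance of domain they identify $\tilde X$ with a trivial vector bundle. The deck groups $H_1(X_b^\#)=H^2_c(X_b^\#)$ then act by translations, which is (2). Put
$$J_d(\alpha)=\int_0^\alpha\frac{ds}{d+1+\cos s}.$$
This is an increasing bijection onto $\mathbf R$, from $\mathbf R$ if $d>0$ and from $(-\pi,\pi)$ if $d=0$.

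In the positive model take $F_1=J_d(\omega_1)$, where $d$ is the distance from $b$ to $\Gamma$. The fibres of $Y-S$ are one-dimensional, so any connection on the $K$-bundle is flat along them and supplies $F_2,F_3$.

In the negative model let $d$ and $e$ be the distances from $b$ to the stem and the bar. We use Whitney's extension device. For a line or plane $H\subseteq\mathbf R^3$, choose a locally finite partition of unity $\lambda_j$ on $\mathbf R^3-H$, and points $b_j$ in a prescribed dense subset of $H$, with $|b-b_j|\le3\operatorname{dist}(b,H)$ on the support of $\lambda_j$. On $H$ itself, read $\sum\lambda_j(b)\,g(b_j)$ as $g(b)$. Now put
$$F_1=J_d(\omega_1),\qquad F_2=\sum\lambda_j(b)\,J_e\big(\omega_2-\arg p(b_j,\omega_1)\big),$$
$$F_3=\arg x_0\quad(r\le0),\qquad F_3=\sum\lambda_j(b)\arg w(b_j,\omega)-\arg x_1\quad(r\ge0).$$
For $F_2$, $H$ is the bar and the $b_j$ avoid the vertex. For $F_3$, $H=\{r=0\}$ and the $b_j$ avoid $\Gamma$. These functions are continuous on $X_w^\#$, since the relevant $b_j$ converge to $b$ as $b$ approaches $H$. By (1.2), on each $\tilde X_b$ the function $F_1$ is a bijection onto $\mathbf R$ in the variable $\omega_1$. So is $F_2$ in the variable $\omega_2$ for fixed $\omega_1$, and so is $F_3$ along the orbits of $K$. $\bullet$

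**Proposition 1.5.** *Fix the balls, the models over them, and the identifications of $\Lambda$ with the first homology of their fibres. Then any two standard compactifications $X,X'$ are isomorphic over $B$.*

Proof. Over each ball the model gives an isomorphism $\Psi$ from $X$ to $X'$, which commutes with $K$ and preserves $\omega$. After translating by a $K$-valued function of $b$, it preserves the zero section. It is the identity on $\Lambda$, so on $T(\Lambda)$ it has the form $\xi\mapsto\xi+\gamma(b,\omega)$, with $\gamma$ valued in the Lie algebra of $K$ and $\gamma(b,0)=0$.

Where an edge ball meets a vertex ball, $K_{\rm edge}\subseteq K_{\rm vertex}\subseteq\ker\omega_1$ in the coordinates of the edge model. This is because the outer terms are spanned by the vanishing and the invariant cycles. Hence $\Psi_{\rm edge}^{-1}\Psi_{\rm vertex}$ has the form
$$(x_0,x_1,\omega_2)\mapsto(e^{i\alpha}x_0,\ e^{-i\alpha}x_1,\ \omega_2+\beta(b,\omega_1)),$$
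with $\alpha$ a function on $Y-S$. Both $\alpha$ and $\beta$ can be taken real-valued and zero at $\omega=0$, since the section and $\Lambda$ are preserved. Cutting them off along the edge joins the $\Psi$'s into one isomorphism near $\Gamma$.

This isomorphism has the form $\xi\mapsto\xi+\gamma(\xi)$, where, in suitable linear coordinates on each fibre, every coordinate is changed by a real function of the later ones. Such a map remains a homeomorphism when $\gamma$ is multiplied by a cut-off function of $b$. So it can be extended by the identity away from $\Gamma$. $\bullet$

## §2. Localizing the Equation.

Let $M,N$ be dual lattices of rank four, and $\Delta\subseteq M_{\mathbf R}$, $\nabla\subseteq N_{\mathbf R}$ dual reflexive polytopes, with $\langle\Delta,\nabla\rangle\ge-1$. We identify a simplex with its set of vertices. A triangulation of $\partial\Delta$ is *unimodular* if each simplex is part of a basis of $M$. It is *coherent* if there is a function $\nu$ on $A=\partial\Delta\cap M$ whose piecewise linear extension is strictly convex on each facet. Fix such triangulations of $\partial\Delta$ and $\partial\nabla$.

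Let $P$ be the non-singular toric variety given by the cones over the simplices of $\partial\nabla$, and $Z\subseteq P$ a non-singular anticanonical hypersurface. Any two such hypersurfaces are diffeomorphic.

For a simplex $\tau=\{n_0,\dots,n_k\}$ of $\partial\nabla$, put
$$A_\tau=\{m\in A\mid\langle m,n\rangle=-1\text{ for all }n\in\tau\}.$$
These are the lattice points of a non-empty face of $\Delta$. Given $m_0\in A_\tau$, the chart $\mathbf C^{k+1}\times(\mathbf C^*)^{3-k}$ of $\tau$ has monomial coordinates $(x,y)$ with
$$x_0\cdots x_k=z^{-m_0}.$$
Here $y$ may be any basis of the characters orthogonal to $\tau$. For $m\in A$, the function $z^{m-m_0}$ is regular on this chart. It is a monomial in $y$ if $m\in A_\tau$, and otherwise it vanishes on the orbit $O_\tau=\{x=0\}$.

For a large number $R$, put $\ell_m=\log|z^m|-R\nu(m)$ and $\theta_m=\arg z^m$. Order $A$, and define functions $L$ and $h$ as follows. Start with $(L,h)=(\ell_m,e^{i\theta_m})$ and $\chi_m=1$ for the first $m$. For each later $m$ in turn, set $\chi_m=\chi(\ell_m-L)$ and replace $(L,h)$ by
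$$\big(L+\varphi(\ell_m-L),\ \ (1-\chi_m)h+\chi_me^{i\theta_m}\big),\qquad\text{where }\varphi(v)=\int_{-\infty}^v\chi.\tag{2.1}$$
Since $\varphi(v)=\max(0,v)$ for $|v|\ge1$, the final $L$ is a smoothed maximum of the $\ell_m$. It is convex in the $\ell_m$, is at least $\max\ell$, and commutes with adding a constant to all of them. Moreover
$$h=\sum a_me^{i\theta_m},\qquad a_m=\frac{\partial L}{\partial\ell_m}=\chi_m\prod_{m'>m}(1-\chi_{m'}),\qquad\sum a_m=1.$$

**Lemma 2.1.** (1) *If $\ell_m<\max\ell-|A|$, then deleting $m$ from the list changes neither $L$ nor $h$.*

(2) *There is an $\epsilon>0$ such that, for all $R$, $\tau$ and $z$, the $m\in A_\tau$ with $\ell_m>\max_{A_\tau}\ell-R\epsilon$ form a simplex.*

Proof. (1) If $a_m>0$, then $L\le\ell_m+1$ after the step $m$, and each later step adds at most $\varphi(1)=1$. So $\max\ell\le\ell_m+|A|$. Under the hypothesis we may therefore lower $\ell_m$, without changing $L$, until it has no effect in (2.1). This holds on an open set, so the derivatives of $L$ are unchanged too.

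(2) If a subset of $A_\tau$ is not a simplex, the mean of $\nu$ over it exceeds the value of $\nu$ at its barycentre by at least some fixed $\epsilon>0$. The mean of the $\ell_m$ over it is then at most $\max_{A_\tau}\ell-R\epsilon$. $\bullet$

By (1), only $A_\tau$ contributes near $O_\tau$. Hence:

(2.2) *Near $O_\tau$, the $a_m$ and the positive function $e^L|x_0\cdots x_k|$ are smooth functions of $|y|$ alone, and $e^{-i\theta_{m_0}}h$ is a smooth function of $y$ alone.*

For $0\le s\le1$ put
$$E_s=(1-s)\sum e^{\ell_m}+se^L,\qquad g_s=\sum\frac{\partial E_s}{\partial\ell_m}e^{i\theta_m}.$$
Then $g_0=\sum e^{-R\nu(m)}z^m$ is a Laurent polynomial, and $g_1=e^Lh$. By (2.2), $G_s=z^{-m_0}g_s$ is smooth near $O_\tau$. So for $t>0$, the function $1-tg_s$ defines a smooth section of the anticanonical bundle of $P$, given near $O_\tau$ by $x_0\cdots x_k-tG_s$. Let $Z_s$ be its zero set.

**Proposition 2.2.** *For $R$ large and then $t$ small, $Z_1$ is a submanifold diffeomorphic to $Z$.*

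Proof. *Step 1. For any list of monomials, if the $\ell_m,\theta_m$ are treated as independent variables, $0$ is a regular value of $g_s$.*

For $s=1$ this follows by induction from the remark after (1.1). For $s<1$, the first derivatives of $E_s$ are positive and its Hessian is positive definite. The $\theta$-derivatives of $g_s$ therefore span $\mathbf C$, unless $e^{i\theta_m}=\varepsilon_m\zeta$ for one number $\zeta$ and signs $\varepsilon_m$. In that case they span $i\zeta\mathbf R$. But the derivative in the direction $\ell=\varepsilon$ is then $\zeta\operatorname{Hess}E_s(\varepsilon,\varepsilon)$, a non-zero real multiple of $\zeta$.

*Step 2. For $R$ large, $0$ is a regular value of $G_s|_{O_\tau}$ for all $s$ and $\tau$.*

Equivalently, it is a regular value on $(\mathbf C^*)^4$ of the function $g_s$ formed from the list $A_\tau$. Suppose there are critical zeros for a sequence $R\to\infty$. Subtract a constant from the $\ell_m$ so that their maximum at the critical zero is $0$; this only rescales $g_s$. Pass to a subsequence on which $s$, the $\theta_m$ and the $\ell_m\in[-\infty,0]$ converge. By Lemma 2.1, the $m$ with finite limit form a simplex, and the others drop out of $g_s$ and $dg_s$ in the limit. The vertices of a simplex are linearly independent, so their $\ell_m,\theta_m$ are independent variables. This contradicts Step 1.

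*Step 3. For $t$ small, the section vanishes transversally for all $s$.*

Otherwise, take critical zeros with $t\to0$ and $s$ convergent, tending to a point of $P$. This point lies on some boundary orbit $O_\tau$. If $G_s=0$ there, Step 2 shows that the $y$-derivative $-t\,d_yG_s$ is surjective nearby. If $G_s\ne0$ there, differentiate at a nearby zero along $\dot x_0=\zeta x_0$, for $\zeta\in\mathbf C$. The result is $t\big(\zeta G_s+O(|\zeta x_0|)\big)$, which is surjective in $\zeta$ for small $x_0$. Both cases are contradictions.

Ehresmann's theorem now gives $Z_1\cong Z_0$, and $Z_0$ is a non-singular anticanonical hypersurface. $\bullet$

Let $T=N\otimes S^1$, and let $T_\tau$ be the subtorus spanned by $\tau$. Recall from [9, §1.3] that $Q=P/T$ is a manifold with corners, with coordinates $|x_j|$ and $\log|y|$. Its boundary $B$ is a three-sphere, the disjoint union of the affine spaces $Q_\tau=O_\tau/T$. Write $\tau(b)=\tau$ for $b\in Q_\tau$. Then $P$ is obtained from $Q\times T$ by dividing by $T_{\tau(b)}$ over each $b\in B$.

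By (2.2), $h$ extends to $Q\times T$. Define
$$X(h)=\{(b,\theta)\in B\times T\mid h(b,\theta)\in[0,\infty)\}/\sim,$$
where $\sim$ divides by $T_{\tau(b)}$ at the points with $h=0$.

**Proposition 2.3.** *For $t$ small, $Z_1$ is homeomorphic to $X(h)$.*

Proof. By (2.2), $\rho=e^{-L}$ extends to $Q$ and vanishes exactly on $B$, and $Z_1$ is given by $\rho=th$. Near $Q_\tau$, the vector field $\sum\partial/\partial|x_j|$ points strictly inwards, annihilates the $a_m$, and strictly increases $\rho$ off $B$. These conditions are convex, so a partition of unity gives such a field near all of $B$.

For small $t$, its flow identifies $\{\rho\le t\}$ with $B\times[0,t]$, in such a way that $\rho$ is the second coordinate and $h$ does not depend on it. Since $|h|\le1$, this collar contains the image of $Z_1$. The equation $\rho=th(b,\theta)$ has one solution $\rho$ if $h\ge0$, and none otherwise. The solution lies over $B$ exactly when $h=0$. $\bullet$

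## §3. The Fibration and its Dual.

On $Q_\tau$ the differences $\ell_m-\ell_{m'}$, for $m,m'\in A_\tau$, are affine functions. For $b\in Q_\tau$, let $\sigma(b)\subseteq A_\tau$ be the simplex on which $\ell_m$ is greatest. Put
$$C(\sigma,\tau)=\{b\in Q_\tau\mid\sigma(b)=\sigma\}.$$
By coherence this is non-empty exactly when $\langle m,n\rangle=-1$ for all $m\in\sigma$ and $n\in\tau$. It is then a relatively open convex polyhedron of dimension $3-\dim\sigma-\dim\tau$.

**Lemma 3.1.** *The $C(\sigma,\tau)$ form a regular cell decomposition of $B$. The cell $C(\sigma,\tau)$ is a face of $C(\sigma',\tau')$ if and only if $\sigma\supseteq\sigma'$ and $\tau\supseteq\tau'$.*

Proof. Near a point of $C(\sigma,\tau)$, choose $m_0\in\sigma$. The functions $r_j=|x_j|-|x_0|$ and $\ell_m-\ell_{m_0}$, for $m\in\sigma-\{m_0\}$, are part of a coordinate system on $B$. The cell of a nearby point is determined by which $|x_j|$ are least and which $\ell_m$, $m\in\sigma$, are greatest. This gives the incidence relation. It also shows that the closure of a cell is a compact manifold with boundary, whose interior is the cell.

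A compact manifold with interior $\mathbf R^d$, $d\le3$, is a ball. Indeed, its boundary is a homology sphere, hence a sphere. Pushing the manifold into its interior along a collar, we can apply the generalized Schoenflies theorem. $\bullet$

Let $\Gamma$ be the union of the cells with $\dim\sigma,\dim\tau\ge1$. It is a trivalent graph, whose edges have $(\dim\sigma,\dim\tau)=(1,1)$. Call a vertex *positive* if this pair is $(1,2)$, and *negative* if it is $(2,1)$. The complement $B_0$ is covered by the open sets
$$U_m=\{b\mid\sigma(b)=\{m\}\},\qquad V_n=\{b\mid\tau(b)=\{n\}\}.$$
The $U_m$ are mutually disjoint, as are the $V_n$, and $U_m$ meets $V_n$ exactly when $\langle m,n\rangle=-1$. Define a local system on $B_0$ by
$$\Lambda|_{U_m}=m^\perp\subseteq N,\qquad\Lambda|_{V_n}=N/\mathbf Zn,\tag{3.1}$$
glued by the projections $m^\perp\to N/\mathbf Zn$.

**Theorem 3.2.** *$Z$ is homeomorphic to a standard compactification of $T(\Lambda)$.*

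Proof. *Step 1. The shear.* Let $b\in Q_\tau$ with $\dim\tau\ge1$. Call $m\in A_\tau$ *active* at $b$ if $\ell_m\ge\max_{A_\tau}\ell-|A|-10$. By Lemma 2.1, for large $R$ the active elements form a simplex, and near $b$ they alone determine $h$. There are at most $4-\dim\tau$ of them.

Suppose there are three, $m_0<m_1<m_2$, so that $\tau$ is an edge. Use the coordinates
$$u_1=\ell_{m_1}-\ell_{m_0},\qquad u_2=\ell_{m_2}-\max(\ell_{m_0},\ell_{m_1}),\qquad\omega_j=\theta_{m_j}-\theta_{m_0}.$$
The point $u=0$ of $Q_\tau$ is a negative vertex. At this point the other $\ell_m$ fall short of the maximum by positive multiples of $R$. So for large $R$ the same triangle is active on the whole square $|u_1|,|u_2|\le5$. In particular, the squares belonging to different negative vertices are disjoint. Near every point where this triangle is active, (2.1) reads
$$h=e^{i\theta_{m_0}}q(u_1,u_2-\delta,\omega),\qquad\delta=\varphi(u_1)-\max(0,u_1).$$
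Here $0\le\delta\le1$, and $\delta=0$ for $|u_1|\ge1$.

Let $D\subseteq Q_\tau$ be the smaller square $|u_1|,|u_2|\le2$. Choose a continuous $\kappa:B\to[0,1]$ which equals $1$ near $D$, is supported in a thin neighbourhood of the larger square, and is $\frac12$-Lipschitz in $u_2$. Since $|\eta+\delta|\le1$, the formula
$$u_2\mapsto u_2+\kappa\cdot(\eta+\delta)$$
defines a homeomorphism of $B\times T$. It preserves $\tau(b)$ and commutes with $T_\tau$. Let $\Phi$ be the product of these shears over all negative vertices, and put $h'=h\circ\Phi$. Then $X(h')\cong X(h)\cong Z$. Our fibration is
$$f:X(h')\to B,\qquad(b,\theta)\mapsto b.$$
It has the section $\theta=0$, because $h'(b,0)=1$. Like $h$, the function $h'$ satisfies
$$h'(b,\theta+\alpha n)=e^{-i\alpha}h'(b,\theta)\qquad\text{for $n\in\tau(b_0)$ and $b$ near $b_0$}.\tag{3.2}$$

*Step 2. The singular fibres.* In the coordinates of Step 1,
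$$h'=e^{i\theta_{m_0}}q\big(u_1,\ u_2+\kappa\eta-(1-\kappa)\delta,\ \omega\big).$$
The correction to $u_2$ lies in $[-1,0]$ and vanishes for $|u_1|\ge1$. Consider the regions $u_1<-2$, $u_1>2$, $u_2<-2$ and $u_2>2$. On them this formula reduces to (2.1) for the lists $(m_0,m_2)$, $(m_1,m_2)$, $(m_0,m_1)$ and $(m_2)$ respectively. So every $b$ with $\dim\tau(b)\ge1$ satisfies one of the following.

(a) $b$ lies in a square $D$, and nearby $h'=e^{i\theta_{m_0}}q(u_1,u_2+\eta,\omega)$.

(b) Near $b$, $h'$ is given by (2.1) for a list of at most two elements, containing $\sigma(b)$.

If $b\in\Gamma$ is of type (b), write $\sigma(b)=\{m_0<m_1\}$. Then $h'=e^{i\theta_{m_0}}p(u_1,\omega_1)$, with $u_1,\omega_1$ defined as before.

Thus all along $\Gamma$ we have $h'=e^{i\theta_{m_0}}w(u,\omega)$, with $w$ as in Example 1.2 and $k=\dim\tau$. By unimodularity, we can choose the chart $(x,y)$ so that $\omega=\arg y$. Since $\theta_{m_0}=-\sum\arg x_j$, the condition $h'\ge0$ says that $\sum\arg x_j=\arg w$ or $w=0$. In the second case, $\sim$ forgets the arguments of the $x_j$ of least modulus. This is exactly the description of $X_w\to\mathbf R^3$ in polar coordinates. So $f$ is the edge model along the edges outside the squares, the positive model at positive vertices, and the negative model near the squares.

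*Step 3. The smooth fibres.* Let $b\in V_n$. By (3.2), an orbit of the circle $T_n$ either contains exactly one point with $h'>0$, or lies in $\{h'=0\}$ and is collapsed. Therefore
$$f^{-1}(V_n)=V_n\times T/T_n.\tag{3.3}$$

Now let $b_0\in U_m$ with $\dim\tau(b_0)\ge1$. Then $h'(b_0,\cdot)$ is nowhere zero, and is homotopic in $\mathbf C^*$ to $e^{i\theta_m}$. In case (b), this is because the coefficient of $e^{i\theta_m}$ exceeds $\frac12$. In case (a), move $b_0$ out of $D$ within its cell; by (1.2), no zero occurs on the way. So on a neighbourhood $O\subseteq U_m$ of $b_0$ we can write, uniquely,
$$h'=|h'|\,e^{i(\theta_m+\psi)},\qquad\psi(b,\theta)\in\mathbf R,\quad\psi(b,0)=0.$$
Take $O$ so small that (3.2) and $\tau(b)\subseteq\tau(b_0)$ hold on it. Then $\psi$ is invariant under $T_{\tau(b_0)}$. We also require that $O$ lie within distance $\frac12\operatorname{dist}(b_0,\Gamma)$ of $b_0$, in some fixed metric.

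Label each such $O$ by a vertex of $\tau(b_0)$, and each $V_n$ by $n$. Average the labels, using a partition of unity subordinate to this cover of $B_0$, to get $\bar n:B_0\to N_{\mathbf R}$. For $b\in O$ we have $\langle m,\bar n(b)\rangle=-1$, and $\psi(b,\cdot)$ is invariant in the direction $\bar n(b)$. Hence
$$\theta\mapsto\theta-\psi(b,\theta)\,\bar n(b)\tag{3.4}$$
is a homeomorphism from the fibre $\{\theta_m+\psi=0\}$ onto $\{\theta_m=0\}=T(m^\perp)$. The formula does not depend on $O$. On $V_n$, outside the supports of the functions attached to the $O$'s, we have $\bar n=n$, so (3.4) agrees with (3.3) under the gluing (3.1). Using (3.4) on the $O$'s and (3.3) outside these supports, we get an isomorphism
$$f^{-1}(B_0)\cong T(\Lambda),$$
which takes the section $\theta=0$ to the zero section.

Finally, near $b_1\in\Gamma$ the vector $\bar n$ lies in the span of $\tau(b_1)$, by the bound on the size of the $O$'s. Also $\psi$ is invariant there under $T_{\tau(b_1)}$, by (3.2). So the isomorphism commutes with $K\subseteq T_{\tau(b_1)}$, and preserves $\omega$, which is the class of $\theta$ modulo $T_{\tau(b_1)}$. All the conditions of Definition 1.3 therefore hold over sufficiently thin balls. $\bullet$

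*Proof of Theorem 0.2.* Apply Theorem 3.2 again, with $\Delta$ and $\nabla$ exchanged. It presents $\check Z$ as a standard compactification of a bundle $T(\check\Lambda)$ over a sphere $\check B$.

The face poset in Lemma 3.1 is symmetric in $\sigma$ and $\tau$. An isomorphism between the face posets of regular cell complexes is induced by a homeomorphism, so we may identify $\check B$ with $B$, cell by cell. This identifies the two graphs, and exchanges the roles of the $U$'s and the $V$'s. By (3.1),
$$\check\Lambda|_{U_m}=M/\mathbf Zm,\qquad\check\Lambda|_{V_n}=n^\perp\subseteq M,$$
glued by $n^\perp\to M/\mathbf Zm$. These are the duals of the lattices in (3.1), and the gluing map is the transpose of the one there. So $\check\Lambda=\Lambda^\vee$, and $\check Z\to B$ is the dual of $Z\to B$. Both fibrations are well-behaved with semistable fibres by Proposition 1.4. By Proposition 1.5, the gluing maps used to form the dual do not matter. $\bullet$

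## §4. The Quintic and its Mirror.

*Proof of Theorem 0.1.* Take
$$\Delta=\{m\in\mathbf R^4\mid m_i\ge-1,\ \textstyle\sum m_i\le1\},\qquad\nabla=\operatorname{conv}(e_1,\dots,e_4,-\textstyle\sum e_i).$$
Triangulate $\partial\nabla$ by its own faces. Then $P=\mathbf P^4$, and $Z$ is any non-singular quintic.

In the integral affine coordinates $t_i=\sum_{j\le i}(m_j+1)$, with $t_0=0$, the polytope $\Delta$ is $\{0\le t_1\le\dots\le t_4\le5\}$. The hyperplanes $t_i-t_j\in\mathbf Z$ cut each unit cube into its 24 standard unimodular simplices, and so triangulate $\Delta$. These simplices are the domains of linearity of the convex function
$$\nu=\sum_{0\le j<i\le4}\ \sum_{l=0}^5|t_i-t_j-l|.$$
The facets of $\Delta$ are at lattice distance one from the origin. So the induced triangulation of $\partial\Delta$ is coherent and unimodular. It cuts each two-face into 25 triangles by lines parallel to its sides. Thus we may take $\check Z=W$, the minimal model chosen in [4, §4]. Theorem 0.2 gives the fibration on the quintic, and a homeomorphism from the total space $\check X$ of its dual to $W$.

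As in [4], $\check X$ is defined only as a topological manifold. Our homeomorphism gives it a smooth structure diffeomorphic to that of $W$. Two published results show that every smooth structure on it has this property.

- By [3, Corollary 1.9 and Theorem 3.8], a Batyrev threefold is simply connected with torsion-free homology whenever the lattice is generated by the lattice points on the edges of the polytope defining the fan. For $W$ this polytope is $\Delta$, which has edges parallel to all four coordinate axes, so the condition holds.
- By [15, Theorem 6], two closed, simply connected, smooth spin six-manifolds with torsion-free homology are diffeomorphic if they are homeomorphic.

Since $c_1(W)=0$, $W$ is spin, and the theorem follows. $\bullet$

*Remark 4.1.* The graph $\Gamma$ for the quintic has $10\cdot25$ negative and $10\cdot5$ positive vertices, as in [4]. Any other coherent unimodular triangulation of $\partial\Delta$ gives another fibration on the same quintic, whose dual is the corresponding toric minimal model of the mirror. This recovers, for these triangulations, the account of flops in [4, Remark 4.5].
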